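# Tightness of the height of Pratt trees along most scales

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the centered height of the Pratt tree of a random prime is tight along a set of scales of density arbitrarily close to one, and is tight in logarithmic density. This is an unconditional, averaged form of the tightness conjectured by Ford, Konyagin and Luca.

## 1 Introduction

Let $H$ be the function on the primes defined by
$$H(2)=1,\qquad H(p)=1+\max_{q\mid p-1}H(q).\tag{1}$$
The letters $p,q,\ell$ always denote primes. A *prime chain* is a sequence of primes, each congruent to $1$ modulo its predecessor, and $H(p)$ is the number of terms in the longest chain ending at $p$. Equivalently, $H(p)$ is the height of the *Pratt tree*, the recursion tree of Pratt's primality certificate for $p$ [Pr]. We write $\mathbb P_x$ for the uniform measure on the primes $p\le x$.

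Ford, Konyagin and Luca modeled the Pratt tree by a branching random walk. This led them to conjecture [FKL, Conjecture 3] that
$$H(p)=e\log\log p-\tfrac32\log\log\log p+E(p),\tag{2}$$
where $E$ is tight under $\mathbb P_x$, with an exponential right tail and a doubly exponential left tail. The model is well understood, see [FKL] and [AF]. Its first generation, the Poisson–Dirichlet law for the prime factors of $p-1$, was recently obtained for the primes in the preprint [OA]. That result does not give independence between generations, and we do not use it.

For $H$ itself, it is shown in [FKL, Theorems 3 and 4] that $\log\log p\ll H(p)\le(\log p)^{0.9503}$ for almost all $p$. The order of the lower bound is due to Kátai. The closest earlier result on fluctuations is [FKL, Theorem 6]. It controls only the left tail, and it assumes that the median of $H$ grows slowly.

We control both tails, with no hypothesis, after discarding a small proportion of the scales. The letters $c,C$ denote positive absolute constants that may change from line to line.

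**Theorem 1.** *There is a non-decreasing integer-valued function $\bar H$, with $\bar H(x)\asymp\log\log x$ for large $x$, such that the following hold.*

*(a) For every $\varepsilon\in(0,1)$ there is a set $\mathcal N\subset\mathbb N$, with $|\mathcal N\cap[1,N]|\ge(1-\varepsilon)N$ for all $N\in\mathbb N$, such that whenever $\lfloor\log\log x\rfloor\in\mathcal N$,*
$$\mathbb P_x\big(|H-\bar H(x)|>z\big)\le Ce^{-c\varepsilon z}\qquad\text{for all }z\ge0.$$

*(b) For all $x\ge16$,*
$$\sum_{p\le x}\frac{|H(p)-\bar H(p)|}{p}\le C\sum_{p\le x}\frac1p .$$

In (a) one may therefore center at the mean or the median. By (b), the primes with $|H(p)-\bar H(p)|>z$ have upper logarithmic density at most $C/z$ among the primes. Theorem 1 is weaker than the full conjecture (2): we do not remove the exceptional scales, identify $\bar H$, or obtain the doubly exponential tail. The next result has no exceptional scales. It says that each height is attained within a window of bounded length in $\log\log x$.

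**Theorem 2.** *There are numbers $1=\tau_1\le\tau_2\le\cdots$ such that for all $h\ge1$ and $t=\log\log x\ge0$,*
$$\mathbb P_x(H>h)\le Ce^{-c(\tau_h-t)},\qquad \mathbb P_x(H<h)\le Ce^{-c(t-\tau_h)}.$$

We use the argument of Dekking and Host [DH], which derives tightness from branching and monotonicity. Combining it with a linear growth bound to extract a dense subsequence is a technique from the study of maxima of random surfaces, see [BDZ] and, without exact independence, [WZ]. For primes, sieve estimates take the place of independence. The published upper bounds on $H$ are far too weak to supply the linear growth. We prove the bound we need, Lemma 7, in Sections 4 and 5.

## 2 Preliminaries

We use the Brun–Titchmarsh inequality, the Bombieri–Vinogradov theorem, the large sieve and upper bound sieves in their standard forms, see [HR] and [IK].

### 2.1 Prime factors of shifted primes

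The following estimates are routine. Similar ones are applied to prime chains in [FKL] and [Fo].

**Lemma 3.** *Let $x\ge e$, let $\mathcal Q$ be a set of primes up to $x$, and put $\sigma=\sum_{q\in\mathcal Q}1/q$. Let $f$ be the $\mathbb P_x$-probability that $p-1$ has a factor in $\mathcal Q$. Then $f\le C\sqrt\sigma$. If $\mathcal Q\subset[2,x^{1/20}]$, then also*
$$f\ge c\min(\sigma,1)-C/\log x,\qquad 1-f\le Ce^{-\sigma}.$$

**Proof.** For the first bound we may assume $x\ge16$ and $0<\eta:=\sqrt\sigma\le1/2$. By Brun–Titchmarsh, the factors $q\le x^{1-\eta}$ contribute $O(\sigma/\eta)$. Otherwise $p=mq+1$ with $2\le m\le x^\eta$. The sieve gives $O(x/(\varphi(m)\log^2x))$ such primes for each $m$, so these contribute $O(\eta)$.

Now let $\mathcal Q\subset[2,x^{1/20}]$. By Bombieri–Vinogradov, the number of factors of $p-1$ in $\mathcal Q$ has mean at least $\sigma-C/\log x$. By Brun–Titchmarsh its second moment is $O(\sigma+\sigma^2)$, so Cauchy–Schwarz gives the second bound. The third is the upper bound sieve that removes the class $0$ modulo all primes up to $x^{1/20}$ and the class $1$ modulo the odd primes of $\mathcal Q$. ∎

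### 2.2 Words

A *word* is a finite, possibly empty, sequence $w=(m_1,\dots,m_n)$ of positive even integers, called *links*. Subwords always consist of consecutive links. The *iterates* of $x$ under $w$ are $x_0=x$ and $x_j=m_jx_{j-1}+1$. We write
$$w(x)=x_n=M(w)x+B(w),\qquad M(w)=m_1\cdots m_n,\qquad 0\le B(w)<M(w).$$
For $i<j$ put $B_{i,j}=B(m_{i+1},\dots,m_j)\ge1$. Note that
$$\ell\mid x_i\ \text{ and }\ \ell\mid x_j\quad\Longrightarrow\quad \ell\mid B_{i,j}.\tag{3}$$
The *weight* of $w$ is $1/M(w)$, and the weight of a set of words is the sum of their weights. We say that $x$ *survives* $w$ modulo $\ell$ if none of $x_0,\dots,x_n$ is divisible by $\ell$. A word is *admissible* if for every $\ell$ some residue survives it. Subwords of admissible words are admissible.

Given $T$, write $M=M^\flat M^\sharp$, where $M^\flat$ is composed of primes at most $T$ and $M^\sharp$ of primes above $T$. The *skeleton* of a word records, for each link $m$, the number $m^\flat$ and the list of dyadic intervals $[2^a,2^{a+1})$ that contain the prime factors of $m^\sharp$, with multiplicity. The weight of the skeleton is $1/M(w)^\flat$.

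**Lemma 4.** *(i) An admissible word $w$ is determined by $M(w)$ and $B(w)$.*

*(ii) The admissible words with $M\le Y$ have total weight $Y^{o(1)}$ as $Y\to\infty$.*

*(iii) The skeletons of these words have total weight $Y^{o(1)}$ as $Y,T\to\infty$.*

**Proof.** (i) Write $w=(w',m)$. If $\ell\mid M(w')$, then $w'(x)\equiv B(w')\pmod\ell$ for all $x$, so $\ell\nmid B(w')$. Hence $m=\gcd(M(w),B(w)-1)$, and we conclude by induction.

(ii) We repeat a computation from [FKL, Section 2]. Let $s>1$ and $Q_z=\prod_{\ell\le z}\ell$. For any unit $b$ modulo $Q_z$,
$$\sum_{m\ge1}m^{-s}\,\#\{\text{units }a:\ ma+1\equiv b \ (\mathrm{mod}\ Q_z)\}=\prod_{\ell>z}(1-\ell^{-s})^{-1}\prod_{\ell\mid(b-1,Q_z)}\frac{\ell-1}{\ell^s-1}.$$
The last product includes $\ell=2$. So for large $z$ the right side is bounded by a constant less than $1$. Iterating, $\sum M(w)^{-s}$ converges when summed over all admissible words, and (ii) follows on letting $s\downarrow1$.

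(iii) Suppose that $M^\sharp$ has $r\le\log Y/\log T$ prime factors, and cut the word at the links that contain them. The skeleton is determined by at most $r+1$ admissible words, at most $r$ integers $m^\flat$, a composition of $r$, and $r$ positive exponents $a$ with sum at most $b=\lfloor\log Y/\log2\rfloor$. The total weight is therefore at most $Y^{s-1}\sum_rC_s^{r+1}\binom br=Y^{s-1+o(1)}$. ∎

We often use (ii) as follows. If a set of words has weight $\gamma$, then the admissible words with $M\le Y$ that contain one of them as a subword have weight at most $\gamma Y^{o(1)}$. We also need Rankin's bound: for $0<\alpha\le1/2$,
$$\sum_{v\ge V,\ v=v^\flat}\frac1v\le V^{-\alpha}\prod_{\ell\le T}(1-\ell^{\alpha-1})^{-1}\le V^{-\alpha}\exp(C_\alpha T^\alpha).\tag{4}$$

### 2.3 A sieve bound for chains

The *scale* of an integer $m\ge2$ is the integer $u=u(m)\ge0$ with $2^{2^u}\le m<2^{2^{u+1}}$. The integers of scale $u$ fill $2^u$ dyadic intervals. The uniform measure on a dyadic interval gives each of its integers $m$ mass at least $1/m$, so weights can be bounded by probabilities. When we sample links in this way, odd values are allowed.

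The next lemma is a variant of the sieve estimates in [FKL, Section 5].

**Lemma 5.** *Let $x$ be a prime, let $u_1,\dots,u_N$ be scales, and put $U_j=\max_{i\le j}u_i$. The words with $u(m_j)=u_j$ for which $x_1,\dots,x_N$ are all prime have weight at most $(2N)^{CN}\prod_j2^{u_j-U_j}$.*

**Proof.** By splitting the word before each increase of $U_j$, we may assume that $U_j=u_1$ for all $j$. Put $L=2^{2^{u_1}}$. Let the $m_j$ be independent and uniform on dyadic intervals $[M_j,2M_j)$ of the given scales. It suffices to show that all $x_j$ are prime with probability at most $(2N)^{CN}(\log L)^{-N}$.

Condition on $m_2,\dots,m_N$. Call $\ell$ *singular* if it divides $xm_2\cdots m_N$ or some $B_{i,j}$ with $i\ge1$, and let $\Xi$ be the sum of $(\log\ell)/\ell$ over singular primes. Splitting at $\ell=e^{2+\Xi}$ shows that their reciprocals sum to at most $\log(2+\Xi)+C$.

Let $\mathcal P$ be the set of nonsingular primes in $(N,L^{1/(4N)}]$. By (3), each of them excludes $N$ residue classes for $m_1$. The large sieve bounds the conditional probability by $2/\sum_d\prod_{\ell\mid d}\frac N{\ell-N}$, where $d\le\sqrt{M_1}$ runs over products of distinct primes of $\mathcal P$. A random product that contains each $\ell\in\mathcal P$ independently with probability $N/\ell$ has expected logarithm at most $\frac14\log L$. By Markov's inequality, the restriction $d\le\sqrt{M_1}$ thus loses at most a factor $2$. The conditional probability is at most
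$$4\exp\Big(-N\sum_{\ell\in\mathcal P}\frac1\ell\Big)\le\Big(\frac{CN^2(2+\Xi)}{\log L}\Big)^N.$$

It remains to show that $\|\Xi\|_N\le CN^4$. We have $B_{i,i+1}=1$. For $j\ge i+2$, choose $s\in[i+2,j]$ with $M_s$ maximal. Then $B_{i,j}=am_s+b\le(2M_s)^N$, where $a=m_j\cdots m_{s+1}B_{i,s-1}$ and $b$ do not involve $m_s$. Taking $j-i$ minimal, we see that every singular $\ell\ne x$ satisfies $\ell\mid am_s+b$ and $\ell\nmid a$ for one of at most $N^2$ such forms, the links themselves included.

Fix a form, and condition on the links other than $m_s$. The primes above $M_s^{1/N}$ contribute at most $NM_s^{-1/N}\log(2M_s)\le CN^2$ to $\Xi$. A product $d$ of at most $N$ smaller primes, coprime to $a$, divides $am_s+b$ with probability at most $2/d$. So the $N$th moment of their contribution is at most twice that of $\sum_\ell\epsilon_\ell(\log\ell)/\ell$, where the $\epsilon_\ell$ are independent Bernoulli variables of mean $1/\ell$. This sum has a finite exponential moment, so its $L^N$ norm is $O(N)$. ∎

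### 2.4 Random affine recursions

**Lemma 6.** *Let $d>1$ be a product of at most four distinct primes, each at least $z\ge2$. Let $m_1,\dots,m_n$ be independent random integers with $|\mathbb E\chi(m_j)|\le\eta_j\le1$ for all nonprincipal characters $\chi$ modulo $d$, where $\prod_j\eta_j\le d^{-4}$. Let $x,a,\alpha_j$ be units and $\beta_j$ residues modulo $d$, and put*
$$v_1=m_1x,\qquad v_{j+1}=m_{j+1}(\alpha_jv_j+\beta_j).$$
*Let $\Pi$ be the probability that all $v_j$ are units and $v_n\equiv a$. Then $d\,\Pi\le1+Cn^2/z$. If moreover $\mathbb P(m_j\equiv b\bmod\ell)\le\rho$ for all $j$, $b$ and $\ell\mid d$, then $d\,\Pi\ge1-Cn^2/z-Cn\rho$.*

**Proof.** Equip $(\mathbb Z/d\mathbb Z)^\times$ with its uniform probability measure. Let $K_j$ and $T_j$ be the operators that transport densities under $v\mapsto m_jv$ and $v\mapsto\alpha_jv+\beta_j$, discarding the mass sent to nonunits. They and their adjoints preserve positivity and are contractions in $L^1$ and $L^2$.

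Write $\bar f$ for the mean of $f$, and $\mathcal E(f)=\|f-\bar f\|_2$. Characters diagonalize $K_j$, and $\|T_j1-1\|_2^2\le4/(z-1)$. So for $f\ge0$ with $\bar f\le1$,
$$\mathcal E(K_jf)\le\eta_j\mathcal E(f),\qquad \mathcal E(T_jf)\le\mathcal E(f)+3z^{-1/2},$$
and the same holds for the adjoints.

Let $\delta_x,\delta_a$ be the densities of the point masses. Their $L^2$ norms are at most $\sqrt d$. Let $i$ be minimal with $\eta_1\cdots\eta_i\le1/d$, and put
$$f=K_iT_{i-1}\cdots T_1K_1\delta_x,\qquad g=T_i^*K_{i+1}^*\cdots K_n^*\delta_a,$$
with $g=\delta_a$ if $i=n$. If $\eta_i\le d^{-2}$, then $\mathcal E(f)\mathcal E(g)\le1/d$. Otherwise $\eta_{i+1}\cdots\eta_n\le1/d$, and both $\mathcal E(f)$ and $\mathcal E(g)$ are at most $4nz^{-1/2}$. In either case
$$\varphi(d)\Pi=\langle f,g\rangle=\bar f\bar g+O(n^2/z).$$
We have $\bar f,\bar g\le1$. Under the last hypothesis, each operator in these products discards mass at most $4\rho$, because every $T_j$ or $T_j^*$ is applied directly after a random multiplication. ∎

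## 3 The recursion and proof of Theorems 1 and 2

Put $X(t)=\exp(e^t)$. For $t\ge0$ define
$$F_h(t)=\mathbb P_{X(t)}(H\ge h),\qquad G_h(t)=\int_0^tF_h(s)\,ds,\qquad \sigma_h(t)=\sum_{p\le X(t),\ H(p)\ge h}\frac1p .$$
Partial summation and Chebyshev's bounds give $cG_h(t)\le\sigma_h(t)\le CG_h(t+1)$. By (1), $H(p)\ge h+1$ exactly when $p-1$ has a prime factor of height at least $h$. Lemma 3 therefore gives $F_{h+1}(t)\le C\sqrt{\sigma_h(t)}$. Since $X(t-3)\le X(t)^{1/20}$, it also gives, for $t\ge3$,
$$F_{h+1}(t)\ge c\min\{G_h(t-3),1\}-Ce^{-t},\tag{5}$$
$$1-F_{h+1}(t)\le C\exp(-cG_h(t-3)).\tag{6}$$

Let $\tau_h$ be the first time at which $G_h$ equals $1$. Then $\tau_1=1$, and integrating (5) shows that
$$\tau_h\le\tau_{h+1}\le\tau_h+C.\tag{7}$$

**Proof of Theorem 2.** Since $F_h\ge F_{h+1}$, we may replace $F_{h+1}$ by $F_h$ in (5) and (6). This is the Dekking–Host step: the recursion now involves a single $h$, with constants that do not depend on it.

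Integrating (5) over a long enough interval, we find an absolute constant $b$ such that
$$G_h(t)\le\tfrac12G_h(t+b)+Ce^{-t}\qquad(0\le t\le\tau_h).$$
Iteration gives $G_h(t)\le2^{-\lfloor(\tau_h-t)/b\rfloor}+Ce^{-t}$. For $t\ge\tau_h/2$ this is at most $Ce^{-c(\tau_h-t)}$. For smaller $t$ we use $G_h(t)\le G_h(\tau_h/2)$ and halve $c$. As $G_h(\tau_h+1)\le2$, it follows that
$$\sigma_h(t)\le Ce^{-c(\tau_h-t)}\qquad(0\le t\le\tau_h).\tag{8}$$
Together with $F_{h+1}\le C\sqrt{\sigma_h}$, this proves the first inequality. For $t\ge\tau_h$, (5) gives $G_h(t)\ge c(t-\tau_h)-C$. Inserting this in (6) proves the second. ∎

To pass from windows in $t$ to windows in $h$, we need to know that the $\tau_h$ do not cluster too often.

**Lemma 7.** *There is a constant $C_0$ such that $h\le C_0\tau_h$ for all $h$.*

We defer its proof to Section 4 and first deduce the main theorem.

**Proof of Theorem 1.** Put $a(t)=\#\{h:\tau_h\le t\}$ and $\bar H(x)=a(\log\log x)$. By Lemma 7, $a(t)\le C_0t$ for $t\ge0$. By (7), $a(t)\gg t$ for $t\ge1$.

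(a) Let $K=8C_0/\varepsilon$, and let $\mathcal N$ be the set of $n$ such that
$$a(n+s)-a(n-s)\le Ks\qquad\text{for all integers }s\ge1.$$
For each $n\le N$ outside $\mathcal N$, choose an interval $(n-s,n+s]$ on which this fails. Necessarily $s<n$. Some subfamily of these intervals has the same union and covers no point more than twice. The number of such $n$ is therefore at most $4a(2N)/K\le\varepsilon N$.

Let $t=\log\log x$ with $n=\lfloor t\rfloor\in\mathcal N$, and let $z\ge1$ be an integer. For $h=a(t)+z$, taking $s=\lceil\tau_h-n\rceil$ gives $\tau_h-t\ge z/K-2$. For $h=a(t)-z\ge1$, taking $s=\lfloor t-\tau_h\rfloor+1$ gives $t-\tau_h\ge z/K-1$. Now apply Theorem 2.

(b) Let $t=\log\log x$ and write
$$|H(p)-\bar H(p)|=\sum_h\big|\mathbf 1_{\{H(p)\ge h\}}-\mathbf 1_{\{p\ge X(\tau_h)\}}\big|.$$
Fix $h$. By (8), the primes $p\le x$ with $H(p)\ge h$ and $p<X(\tau_h)$ have reciprocal sum at most $Ce^{-c(\tau_h-t)_+}$. Primes $p\le x$ with $H(p)<h$ and $p\ge X(\tau_h)$ exist only if $\tau_h\le t$. By partial summation and Theorem 2, their reciprocal sum is at most $C\int_{\tau_h}^\infty(1-F_h)\le C$. Finally, $\sum_he^{-c(\tau_h-t)_+}\le Ct$ by Lemma 7, and Mertens' theorem completes the proof. ∎

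## 4 Proof of Lemma 7

We argue by contradiction. If the lemma fails, long prime chains are so numerous that they have a stationary limit in which typical words are, up to subexponential factors, no more likely than their weight. As before, $Q_y=\prod_{\ell\le y}\ell$.

**Lemma 8.** *Suppose that Lemma 7 is false. Then there is a stationary sequence $(m_j,\xi_j,\iota_j)_{j\in\mathbb Z}$, where $m_j$ is a positive even integer, $\xi_j\in\prod_\ell(\mathbb Z/\ell\mathbb Z)^\times$, $\iota_j\in\mathbb R$ and $\xi_j=m_j\xi_{j-1}+1$. With $u_j=u(m_j)$, it has the following properties.*

*(i) $\iota_0$ is integrable and $\mathbb E\iota_0\le0$.*

*(ii) $\mathbb E|u_1-u_0|<\infty$, and $\mathbb E\max_{0\le i\le N}(u_i-u_0)\le C\log2N$ for all $N\ge1$.*

*(iii) Suppose that to each residue $x$ modulo $Q_y$ we attach a set $\mathcal W(x)$ of words of length $n$, of weight at most $\gamma$. Then for every $D$,*
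$$\mathbb P\big((m_1,\dots,m_n)\in\mathcal W(\xi_0),\ \iota_1+\dots+\iota_n<D\big)\le e^D\gamma.$$

By Birkhoff's theorem, the forward and backward averages of $\iota_j$ converge almost surely to a common limit. By (i), the event $\Omega_0$ that this limit is at most $0$ has positive probability. Likewise $u_{\pm n}/n$ converges almost surely, by (ii), and stationarity forces the limit to be $0$. Every word occurring in the sequence is admissible.

The next two lemmas say that $\xi_0$ avoids small sets of residues, and that outside suitable small sets few words can be survived.

**Lemma 9.** *For $y\in\mathbb N$, let $E_y$ be a deterministic set of at most $e^{y/1000}$ residues modulo $Q_y$. Almost surely on $\Omega_0$, we have $\xi_0\bmod Q_y\notin E_y$ for all large $y$.*

For positive integers $K,n,S$, let $\mathcal V_K(n,S)$ be the set of admissible words of length $2n$ with
$$m_1\cdots m_n\ge e^{S/K},\qquad m_1\cdots m_{2n}\le e^S,\qquad u(m_1)+\sum_{j=2}^{2n}|u(m_j)-u(m_{j-1})|\le Kn.$$

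**Lemma 10.** *For every $K$ there are $\varepsilon>0$ and sets $E_y$ as in Lemma 9 such that the following holds for all large $n$ and all $S$. If $\xi\bmod Q_y\notin E_y$ for all integers $y\in[e^{\varepsilon S},e^S]$, then the words of $\mathcal V_K(n,S)$ that $\xi$ survives modulo every $\ell\le e^S$ have weight at most $e^{-\varepsilon n}$.*

These three lemmas are proved in Section 5.

**Proof of Lemma 7.** Suppose the lemma is false, and fix $K$. Consider the event that $\xi_0$ satisfies the hypothesis of Lemma 10, that $(m_1,\dots,m_{2n})\in\mathcal V_K(n,S)$, and that $\iota_1+\dots+\iota_{2n}<\varepsilon n/2$. By Lemmas 8(iii) and 10, it has probability at most $e^{-\varepsilon n/2}$ for large $n$. By Borel–Cantelli, almost surely and for every $K$, it occurs for only finitely many pairs $(n,S)$ in which $S\le e^n$ is a power of $2$.

On the other hand, put $S_n=\log(m_1\cdots m_n)$. Lemma 8(ii) and Fatou's lemma give $\liminf_r r^{-1}\log S_{2^r}<\infty$ almost surely. Hence $\liminf_nS_{2n}/S_n<\infty$. Also $S_{2n}=e^{o(n)}$ and $\sum_{j=2}^{2n}|u_j-u_{j-1}|=O(n)$ almost surely. Take $S$ to be the power of $2$ in $[S_{2n},2S_{2n})$. Then for some random $K$ we have $(m_1,\dots,m_{2n})\in\mathcal V_K(n,S)$ for infinitely many $n$. On $\Omega_0$, the other two conditions hold for all large $n$, by Lemma 9 and the definition of $\Omega_0$. This contradicts $\mathbb P(\Omega_0)>0$. ∎

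## 5 Proof of Lemmas 8, 9 and 10

### 5.1 The stationary limit

We begin with an estimate that prevents the links from escaping to infinity. Given an integer $A\ge100$, call a prime $x'$ *$u$-irregular* if
$$\sum_{u(m)=u,\ mx'+1\text{ prime}}\frac1m>\frac{C_1}{\log A},$$
where $C_1$ is a large absolute constant.

**Lemma 11.** *Fix $A,N,D$, and put $R=4800A^2$. Let $u$ be large and let $x$ be any prime. Consider the words of length at most $N$ that begin with a link of scale $u$, have at least $R$ links of scale $u$, and have no link of scale above $u+D$. Those for which $w(x)$ is a $u$-irregular prime have weight at most $2^{-u}$.*

**Proof.** Put $L=2^{2^u}$. Implied constants in $O(\cdot)$ may depend on $A,N,D$. Fix the length, and the positions and values of the links whose scale is not $u$. Let the other $n$ links be independent and uniform on given dyadic intervals of scale $u$. Fix also a dyadic interval $[M,2M)$ of scale $u$. Summing over all these choices costs a factor $(\log L)^{O(1)}$. It therefore suffices to show that, outside an event of probability $O(L^{-1/8})$, if $x'=w(x)$ is prime then
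$$\#\{m\in[M,2M):mx'+1\text{ prime}\}\le\frac{CM}{\log A\,\log L}.\tag{9}$$

The random links drive a recursion $v_1,\dots,v_n$ as in Lemma 6, and $x'=\alpha_nv_n+\beta_n$. The $\alpha_j,\beta_j$ are fixed positive integers of size $L^{O(1)}$.

Put $Z=L^{12A}$ and $\kappa=1/(100A)$. For a random link $m'$ with range $[M',2M')$, choose $s=O(1)$ with $Z^2\le M'^s\le Z^3$. By the multiplicative large sieve and the divisor bound, the sum of $|\mathbb E\chi(m')|^{2s}$ over primitive characters of conductor at most $Z$ is at most $Z^{o(1)}$. So at most $Z^{6\kappa+o(1)}\le L$ of them have $|\mathbb E\chi(m')|>L^{-\kappa}$.

Let $\mathcal P$ consist of the primes in $(L^3,L^{3A}]$ that divide none of the following numbers: the conductors of these characters, $x$, the $\alpha_j$, and $m\beta_n+1$ for $m\in[M,2M)$. We have removed $O(L^2)$ primes, so $\lambda:=\sum_{\ell\in\mathcal P}1/\ell=\log A+o(1)$.

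Let $\nu(m)$ count the $\ell\in\mathcal P$ with $\ell\nmid v_1\cdots v_n$ and $\ell\mid mx'+1$. The last condition prescribes a unit value of $v_n$ modulo $\ell$. Since $L^{-\kappa R}=Z^{-4}$, Lemma 6 applies, with $\rho=1/L$, to any product of at most four primes of $\mathcal P$. No $\ell$ is counted for two different $m,m'\in[M,2M)$. Thus the joint moments of $\nu(m),\nu(m')$ of order at most four agree, up to $O(1/L)$, with those of two independent Poisson variables of mean $\lambda$.

Put $Y(m)=(\nu(m)-\lambda)^2$. For every fixed set $I\subset[M,2M)$, Cauchy–Schwarz now gives $\mathbb E|\sum_{m\in I}(Y(m)-\lambda)|=O(ML^{-1/2})$. Hence, with probability $1-O(L^{-1/8})$,
$$\sum_{d\le L^{1/8}}\ \sum_{b\bmod d}\ \Big|\sum_{m\in[M,2M),\ m\equiv b\ (d)}(Y(m)-\lambda)\Big|\le ML^{-1/8}.$$
On this event, apply an upper bound sieve of level $L^{1/8}$ to the numbers $mx'+1$, weighted by $Y(m)$. It shows that the sum of $Y(m)$ over the $m$ counted in (9) is at most $C\lambda M/\log L$. For these $m$ we have $\nu(m)\le1$, so $Y(m)\ge\lambda^2/4$. This proves (9). ∎

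**Proof of Lemma 8.** Let $k\to\infty$ along a sequence with $\tau_{k+2}=o(k)$, and put $X=X(\tau_{k+2})$. The primes $p\le X$ with $H(p)\ge k+2$ have reciprocal sum at least $c$. Each of them ends a chain $x_0,\dots,x_k$ of odd primes, whose word $w$ satisfies $p\ge x_0M(w)$. Since $\sum_{q\le X}1/q=o(k)$, there is an odd prime $x_0$ such that the words of the chains $x_0,\dots,x_k\le X$ have total weight $W\ge1/k$.

Choose one of these words with probability proportional to its weight. Let $\mathcal F_j$ be generated by its first $j$ links, let $\pi_j$ be the conditional probability of the observed value of $m_j$ given $\mathcal F_{j-1}$, and put $\iota_j=\log(m_j\pi_j)$. Then
$$\iota_1+\dots+\iota_k=-\log W\le\log k.\tag{10}$$
For any $\mathcal F_j$-measurable nonnegative function $\psi$ on words,
$$\mathbb E\big[\psi(m_{j+1},\dots,m_{j+n})\,e^{-\iota_{j+1}-\dots-\iota_{j+n}}\mid\mathcal F_j\big]\le\sum_w\frac{\psi(w)}{M(w)},\tag{11}$$
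where $w$ runs over the words of length $n$ under which all iterates of $x_j$ are prime. Put $u_0=0$, $u_j=u(m_j)$ and $\Delta_j=u_j-u_{j-1}$. Note that $\max_ju_j=o(k)$. Let $J$ be uniform on $\{1,\dots,k\}$, independently of the word.

*Step 1: the scales vary slowly.* Cut $\{1,\dots,k\}$ into blocks after each index in a given class modulo $N$. Let $U_j$ be the maximum of $u_i$ over the $i\le j$ in the block of $j$. On each block apply (11) with $\psi=\prod_j2^{U_j-u_j}(1+|\Delta_j|)^{-2}$. By Lemma 5, the right side is at most $(2N)^C$ to the power of the length of the block. Jensen's inequality and (10) give
$$\mathbb E(U_J-u_J)\le C\,\mathbb E\log(1+|\Delta_J|)+C\log2N.\tag{12}$$
For $N=2$, the two choices of class bound $\mathbb E\Delta_J^-$. Since $\mathbb E\Delta_J=o(1)$, we conclude that $\mathbb E|\Delta_J|\le C$.

Next use (12) with blocks of length $2N$ and average over the classes. This bounds the mean of $\max_{J-N\le i\le J}u_i-u_J$ by $C\log 2N$. The sum of $u_{j+N}-u_j$ telescopes to $o(k)$, so for fixed $N$ and large $k$,
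$$\mathbb E\max_{|i-J|\le N}(u_i-u_J)\le C\log2N.\tag{13}$$
For blocks of length one, (11) gives $\mathbb E[e^{-\iota_J}(1+|\Delta_J|)^{-2}]\le C$. By Hölder's inequality, $\mathbb Ee^{-\iota_J/3}\le C$. Thus $\iota_J^-$ is uniformly integrable, and $\mathbb E|\iota_J|\le C$ by (10).

*Step 2: scales repeat.* In a block of length $N$, the indices $j$ with $\max_{|i-j|\le N}(u_i-u_j)\le\sqrt N$ carry at most $\sqrt N+1$ different scales. Fix $R$. By (13), the probability that fewer than $R$ of the $N$ indices preceding $J$ have scale $u_J$ is therefore $O((R+\log2N)/\sqrt N)$ for large $k$.

*Step 3: $m_J$ is tight.* Fix $\eta>0$. Choose $D_0$ so that $|\Delta_J|,|\iota_J|\le D_0$ outside an event of probability $\eta$. By (11), the probability that these bounds hold and $x_{J-1}$ is not $u_J$-irregular is at most $(2D_0+1)e^{D_0}C_1/\log A$. Choose $A$ to make this less than $\eta$, and let $R=4800A^2$. Choose $N$ so that the probability in Step 2 is less than $\eta$. Finally choose $D$ so that, outside an event of probability $\eta$, we have $J>N$ and $|\Delta_i|,|\iota_i|\le D$ for $J-N\le i\le J$.

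Suppose that none of these four exceptional events occurs, and that $u_J=u$. Let $i\ge J-N$ be the first index of scale $u$. Then $(m_i,\dots,m_{J-1})$ is one of the words bounded in Lemma 11, with $x=x_{i-1}$ and with $ND$ in place of $D$. By (11), for large $u_*$,
$$\limsup_k\mathbb P(u_J\ge u_*)\le4\eta+Ne^{ND}\sum_{u\ge u_*}2^{-u}.$$
This proves tightness.

*Step 4: passing to the limit.* Take a subsequential limit in law of $\big(m_{J+j},(x_{J+j}\bmod\ell)_\ell,\iota_{J+j}\big)_j$. It is stationary and satisfies the recursion. The residues are units, because each $\ell$ occurs at most once in a chain. Properties (i) and (ii) follow from (10), Step 1 and Fatou's lemma. For a residue $x$ modulo $Q_y$ and a word $w$ of length $n$, the inequality
$$\mathbb P\big(\xi_0\equiv x,\ (m_1,\dots,m_n)=w,\ \iota_1+\dots+\iota_n<D\big)\le e^D\,\mathbb P(\xi_0\equiv x)/M(w)$$
follows from (11), since the event on the left is open. Summing over $x$ and $w$ gives (iii). ∎

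### 5.2 The residues avoid small sets

**Proof of Lemma 9.** Let $y$ be large, and fix units $x,a$ modulo $Q_y=e^{(1+o(1))y}$. Consider the admissible words that $x$ survives modulo all $\ell\le y$ and that map $x$ to $a$. We claim that those of the following two types have weight at most $e^{-y/120+o(y)}$, uniformly in $x$ and $a$.

- Type I: words $(m,w)$ with $M(w)<e^{y/20}$ and $e^{y/20}\le m\le\exp(e^{y/4})$.
- Type II: words $w$ with $e^{y/20}\le M(w)\le e^{y/10}$.

In type I, $w$ determines $m$ modulo $Q_y/\gcd(Q_y,M(w))\ge e^{y/2}$. The sum of $1/m$ is thus at most $2e^{-y/20}$, and we sum over $w$ by Lemma 4(ii).

In type II, $M(w)$ determines $B(w)$ modulo $Q_y$, and so determines $w$ by Lemma 4(i). Take $T=y^2$. By (4) with $\alpha=1/3$, the words with $M^\flat\ge e^{y/40}$ have weight at most $e^{-y/120+o(y)}$. It remains to treat those with $M^\sharp>e^{y/40}$.

We may assume that there are two distinct words of type II, with coefficients $(M_1,B_1)$ and $(M_2,B_2)$. Put $\beta=M_1-M_2\ne0$ and $\alpha=B_2-B_1$, so that $\beta x\equiv\alpha\pmod{Q_y}$. For any word of type II, the integer $(M-M_1)\alpha+(B-B_1)\beta$ is divisible by $Q_y$ and has absolute value at most $2e^{y/5}$. It therefore vanishes.

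Define integers $N_0=\alpha$ and $N_j=m_jN_{j-1}+\beta$. The last of them is $M\alpha+B\beta$, which is the same for all words of type II. We have $|N_j|\le2e^{y/5}$. Moreover $N_j\ne0$, since $N_j\equiv\beta x_j\pmod{Q_y}$ and $x_j$ is a unit.

Now reconstruct the word backwards from its skeleton. Each prime factor of $m_j^\sharp$ divides the known nonzero integer $N_j-\beta=m_jN_{j-1}$, so it has at most $y$ possible values. A skeleton with $r$ large prime factors thus corresponds to at most $y^r$ words. Each of these has $M^\sharp\ge\max(y^{2r},e^{y/40})\ge y^re^{y/80}$. By Lemma 4(iii), the total weight is at most $e^{-y/80+o(y)}$. This proves the claim.

Let $w=(m_{-n+1},\dots,m_0)$ be the longest word ending at time $0$ with $M(w)\le e^{y/10}$. Then $n+1<y$. Since $u_{-j}=o(j)$ almost surely, for large $y$ either $w$ has type II or $(m_{-n},w)$ has type I, with $a=\xi_0$ and with $x$ the residue at the start of the word. On $\Omega_0$, the sum of the $\iota_j$ over this word is less than $y/1000$ for large $y$.

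By Lemma 8(iii), the claim, and a union bound over the length, the probability that such a word exists and $\xi_0\bmod Q_y\in E_y$ is at most $y\,e^{2y/1000-y/120+o(y)}$. This is summable, and Borel–Cantelli applies. ∎

### 5.3 The roots of words are equidistributed

Fix $\delta=10^{-4}$. Let $\mathcal L$ be a set of at least $\delta y/\log y$ primes in $(\delta y,y]$. For $\ell\in\mathcal L$, let $R_\ell$ be a set of $\lceil y^\delta\rceil$ residues modulo $\ell$. Put
$$\mu=\sum_{\ell\in\mathcal L}\frac{|R_\ell|}\ell=y^{\delta+o(1)},\qquad \nu(v)=\#\{\ell\in\mathcal L:\ \ell\nmid M(v),\ -B(v)/M(v)\in R_\ell\}.$$

**Lemma 12.** *There is an absolute constant $A_0$ such that, for every fixed $A$ and all large $y$, uniformly in $\mathcal L$ and the $R_\ell$, the admissible words with $y^{A_0}\le M(v)\le y^A$ and $\nu(v)<\mu/2$ have weight at most $y^{-\delta/3}$.*

In the last step of the proof we bound collisions on average over the modulus. This device appears in Gallagher's larger sieve [Ga] and in work on the Chung–Diaconis–Graham process, see [EV].

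**Proof.** Implied constants may depend on $A$. Words in this proof have length $O(\log y)$, and a nonzero integer of size $y^{O(1)}$ has $O(1)$ prime factors in $\mathcal L$. Take $T=(\log y)^{500}$.

*Step 1: words with $M^\sharp\ge y^{3200}$.* By [Mo, Theorem 12.2], the primitive $L$-functions of conductor at most $Q$ have in total $O((Q^2V)^{3(1-\sigma)}\log^{14}QV)$ zeros with $\Re s\ge\sigma\ge1/2$ and $|\Im s|\le V$. Take $Q=y^2$, $V=y^{10}$ and $\sigma=0.99$. Remove from $\mathcal L$ the primes that divide the conductor of a character with such a zero. There are at most $y^{1/2}$ of them, so $\mu$ changes by $o(1)$.

Let $d$ be a remaining prime or a product of two distinct ones, and let $\chi$ be nonprincipal modulo $d$. The explicit formula [Da, Chapter 19] gives
$$\sum_{p\le P}\chi(p)\log p\ll(P^{0.99}+Py^{-10})\log^2(Py).$$
For $T/2\le P\le y^A$, the mean of $\chi$ over the primes in $[P,2P)$ therefore has modulus at most $\max(P^{-1/200},y^{-8})$.

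Fix a skeleton, and choose its large primes independently and uniformly from their dyadic intervals $[P,2P)$. The weight of a word with this skeleton is at most its probability times the weight of the skeleton. The product of the $P$ is at least $y^{1600}$. So Lemma 6 applies, with $\prod\eta_j\le y^{-8}\le d^{-4}$, $\alpha_j=\beta_j=1$ and $a=-1$.

Let $\mathcal A_{\ell,x}$ be the event that $\ell\nmid M(v)$ and that the last iterate of $x$ is the only one divisible by $\ell$. By Lemma 6, for $\ell\ne\ell'$,
$$\mathbb P(\mathcal A_{\ell,x})\le\frac{1+\epsilon}\ell,\qquad \mathbb P(\mathcal A_{\ell,x}\cap\mathcal A_{\ell',x'})\le\frac{1+\epsilon}{\ell\ell'},\qquad \epsilon=O\Big(\frac{\log^2y}y\Big).$$
For fixed $\ell$ these events are disjoint. By (3), one of them occurs for all but $O(\log y)$ primes $\ell$. Let $\nu'\le\nu$ count the events $\mathcal A_{\ell,x}$ with $x\in R_\ell$ that occur. Applying the first bound to the $x\notin R_\ell$ gives $\mathbb E\nu'\ge\mu-O(\log^2y)$. The two bounds also give $\mathbb E\nu'^2\le\mu^2+O(\mu)$. By Chebyshev's inequality, $\mathbb P(\nu<\mu/2)\le y^{-\delta+o(1)}$. We sum over skeletons by Lemma 4(iii).

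*Step 2: cutting the other words.* Let $r(M)$ be the number of admissible words with product $M$. Let $\mathcal M$ be the set of $M\in[y^{7200},y^A]$ with $M^\sharp<y^{3200}$. By (4) with $\alpha=1/1000$, we have $\sum_{M\in\mathcal M}1/M\le y^{-4+o(1)}$. At a cost of $y^{-1+o(1)}$ in weight, discard the words that have a link in $\mathcal M$, or a subword with product $M\in\mathcal M$ and $r(M)\le y^3$.

All links of the remaining words are less than $y^{7200}$. Put $k=16/\delta$ and $A_0=14400(k+3)$. Each remaining word begins with $k+3$ consecutive *pieces* with products in $[y^{7200},y^{14400})$, and each piece has $r(M)>y^3$.

Let $\Phi$ be the completely additive function with $\Phi(p)=\max\{0,\log(p/\log y)\}$. We claim that
$$r(M)\le y^{o(1)}Me^{-\Phi(M)}\quad(M\le y^A),\qquad\qquad\sum_{M\le y^A}e^{-2\Phi(M)}\le y^{o(1)}.\tag{14}$$
For the first bound, use Lemma 4(iii) with $\log y$ in place of $T$. Given $M$, there are at most $y^{o(1)}M^\flat$ skeletons. The $s\le\log y$ large prime factors of $M$ can be placed in a skeleton in at most $s!\le(\log y)^s$ ways. For the second bound, note that for any fixed $\alpha>0$ the sum is at most
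$$y^{A\alpha}\prod_p\big(1-p^{-\alpha}\min\{1,p^{-2}\log^2y\}\big)^{-1}=y^{A\alpha+o(1)}.$$

*Step 3: some piece has $\Phi(M)\le\frac\delta4\log y$.* By (14), there are at most $y^{\delta/2+o(1)}$ such $M$. Fix one, together with the subwords before and after the piece. The piece has weight $1/M$ and is determined by its coefficient $B\in[0,M)$. For $\ell\nmid M(v)$, the root $-B(v)/M(v)$ is an invertible affine function of $B$ modulo $\ell$. If $B$ is uniform on $[0,M)$, then $\nu$ has mean $\mu+o(1)$ and variance $O(\mu)$. So a proportion $O(1/\mu)$ of the $B$ give $\nu<\mu/2$. The weight in this case is at most $y^{-\delta/2+o(1)}$.

*Step 4: every piece has $\Phi(M)>\frac\delta4\log y$.* Write $v=(v_1,\dots,v_5)$, where $v_1,v_2,v_4$ are single pieces and $v_3$ consists of $k$ pieces. Let $M_i,B_i$ be the coefficients of $v_i$. Then $\Phi(M_3)\ge4\log y$, and the root of $v$ is
$$\theta=-\sum_{i=1}^5\frac{B_i}{M_1\cdots M_i}.$$

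Fix $M_1,M_2,M_4$ and $v_5$. Choose $v_1,v_2,v_4$ independently and uniformly among the admissible words with these products. Independently, choose $v_3$ with probability proportional to its weight among the admissible words with $M\le y^A$ and $\Phi(M)\ge4\log y$. We may assume that these have weight at least $1/y$, since otherwise the present case is negligible. By Lemma 4(ii), it suffices to show that $\mathbb P(\nu<\mu/2)\le y^{-\delta/2+o(1)}$.

By Lemma 4(i) and (14), each of $B_1,B_2,B_4,M_3$ takes any given value with probability at most $y^{-2}$. Let $\gamma(d)$ be the largest, over these four variables, of the probability that two independent copies agree modulo $d$. Counting divisors of their difference gives
$$\sum_d\gamma(d)=O(1),\tag{15}$$
where $d$ runs over the primes of $\mathcal L$ and the products of two distinct ones. Remove from $\mathcal L$ the primes that divide $M_1M_2M_4M_5$ or have $\gamma(\ell)>y^{-0.9}$. There are $O(y^{0.9})$ of them, so $\mu$ changes by $o(1)$.

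For a remaining $d$, put $f_i(b)=\mathbb Ee^{2\pi\mathrm i bB_i/d}$. By Parseval, $\sum_b|f_i(b)|^2\le d\gamma(d)$ for $i=1,2,4$. Given $v_3$ with $(M_3,d)=1$, the Fourier coefficient of $\theta$ at a unit $b$ has modulus
$$\Big|f_1\Big(\frac b{M_1}\Big)\,f_2\Big(\frac b{M_1M_2}\Big)\,f_4\Big(\frac b{M_1M_2M_3M_4}\Big)\Big|.$$
By Cauchy–Schwarz, the expectation of the last factor over the event $(M_3,d)=1$ is at most $d^{1/2}\gamma(d)$. The product of the first two factors sums over $b$ to at most $d\gamma(d)$. So the frequencies with denominator exactly $d$ contribute at most $d^{3/2}\gamma(d)^2$ in total. For prime $d$ this is at most $y^{-0.3}$.

Let $I_\ell$ be the indicator that $\ell\nmid M_3$ and $\theta\in R_\ell$. Fourier inversion gives
$$\mathbb EI_\ell=\frac{|R_\ell|}\ell\big(\mathbb P(\ell\nmid M_3)+O(y^{-0.3})\big),$$
$$\mathbb EI_\ell I_{\ell'}\le\frac{|R_\ell||R_{\ell'}|}{\ell\ell'}\big(1+2y^{-0.3}+y^3\gamma(\ell\ell')^2\big)\qquad(\ell\ne\ell').$$
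In particular, $\sum_\ell I_\ell$ has mean $\mu+o(1)$. By (15), the last term contributes $O(y^{3\delta/2})$ when summed over the pairs with $\gamma(\ell\ell')\le y^{-1-\delta/2}$. There are $O(y^{1+\delta/2})$ other pairs, and for them we use $\mathbb EI_\ell I_{\ell'}\le\mathbb EI_\ell=O(y^{\delta-1})$. So the variance of $\sum_\ell I_\ell$ is $O(y^{3\delta/2})$, and Chebyshev's inequality completes the proof. ∎

### 5.4 Revealing one prime at a time

**Proof of Lemma 10.** Let $A\ge KA_0$ be a large integer, chosen below, and put $\varepsilon=\delta/(6A^2)$. We may assume that $\mathcal V=\mathcal V_K(n,S)$ is nonempty, so that $n\le S$. Call $y$ *relevant* to $(n,S)$ if it is a power of $1/\delta$ and
$$e^{S/A^2}\le\delta y<y\le e^{S/A}.$$

*The initial weight.* Put $y_0=e^{S/A^2}$. For a unit $x$ modulo $Q_{y_0}$, the sieve bounds the sum of $1/m$, over the $m$ of scale $u$ with $(mx+1,Q_{y_0})=1$, by $C(1+2^u/\log y_0)$. The words of $\mathcal V$ have at most $2^{Kn}3^{2n}$ different sequences of scales, and each satisfies $\sum_j2^{u_j}\le2S$. So the words of $\mathcal V$ that $\xi$ survives modulo all $\ell\le y_0$ have weight at most
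$$2^{Kn}C^ne^{2A^2}\le e^{C_2Kn}\tag{16}$$
for large $n$, where $C_2$ is absolute.

*Weak residues.* Let $y$ be relevant and put $b=\delta y/\log y$. Let $\mathcal W\subset\mathcal V$ have weight $W\ge e^{-\varepsilon S}$, so that $W\ge y^{-\delta/6}$. Call a residue modulo $\ell$ *weak* for $\mathcal W$ if the words of $\mathcal W$ that it does not survive have weight less than $nW/(4\ell)$. We claim that fewer than $b$ primes in $(\delta y,y]$ have $y^\delta$ or more weak residues.

Otherwise we can choose $\mathcal L$ and sets $R_\ell$ of weak residues as in Section 5.3. Let $\nu^*(w)$ count the pairs $(\ell,x)$ with $x\in R_\ell$ such that $x$ does not survive $w$ modulo $\ell$. By weakness, the weighted average of $\nu^*$ over $\mathcal W$ is less than $n\mu/4$.

On the other hand, apply Lemma 12, with $A^2$ in place of $A$, to the prefixes of lengths $n+1,\dots,2n$. Outside a set of words of weight at most $y^{-\delta/3+o(1)}=o(W)$, all these prefixes have $\nu\ge\mu/2$. By (3), for only $O(n^2)$ primes $\ell$ do two prefixes have a common root. So $\nu^*\ge n\mu/2-O(n^3)$ outside that set. As $n=O(\log y)$, this is a contradiction, and the claim follows.

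*The exceptional sets.* Given $\xi\bmod Q_y$, first reveal its residues modulo all $\ell\le\delta y$. At each stage, let $\mathcal W$ be the set of words of $\mathcal V$ that $\xi$ survives modulo all primes revealed so far. Stop if $\mathcal W$ has weight less than $e^{-\varepsilon S}$, or if fewer than $b$ primes in $(\delta y,y]$ are unrevealed. Otherwise, reveal $\xi$ modulo the least unrevealed prime in $(\delta y,y]$ that has fewer than $y^\delta$ weak residues for $\mathcal W$. Such a prime exists by the claim.

Call $\xi\bmod Q_y$ *exceptional* if the weight is still at least $e^{-\varepsilon S}$ when the procedure stops, and fewer than $b$ of the steps revealed a residue that was not weak. An exceptional residue is determined by its reduction modulo $Q_{\delta y}$, the set of steps that revealed weak residues, the choices made at those steps, and at most $2b$ further residues. For large $y$, the number of exceptional residues is therefore at most
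$$Q_{\delta y}\,2^{\pi(y)}\,y^{\delta\pi(y)}\,y^{2b}\le e^{7\delta y}.$$
Each $y$ is relevant to $O(\log^2y)$ pairs $(n,S)$ with $n\le S$. Let $E_y$ be the union of the corresponding exceptional sets for large $n$, with $E_y$ empty for small $y$. Then $|E_y|\le e^{y/1000}$.

*Conclusion.* Suppose that $\xi$ satisfies the hypothesis of the lemma, so that it is not exceptional for any relevant $y$. If the surviving weight ever falls below $e^{-\varepsilon S}\le e^{-\varepsilon n}$, we are done. Otherwise, for each relevant $y$, the primes in $(\delta y,y]$ multiply the surviving weight by at most
$$\Big(1-\frac n{4y}\Big)^{b}\le\exp\Big(-\frac{\delta n}{4\log y}\Big).$$
These intervals are disjoint, and the sum of $1/\log y$ over relevant $y$ is $(\log A+o(1))/\log(1/\delta)$. Choose $A$ so large that $\delta\log A>8(C_2K+1)\log(1/\delta)$. By (16), the final weight is then at most $e^{-n}$. ∎
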